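\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{num}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathscr A}
\newcommand{\cH}{\mathscr H}
\newcommand{\cK}{\mathscr K}
\newcommand{\cN}{\mathscr N}
\newcommand{\cR}{\mathscr R}
\newcommand{\cW}{\mathscr W}
\newcommand{\et}{\text{\'et}}
\newcommand{\Ainf}{\mathbb A_{\mathrm{inf}}}
\newcommand{\MU}{\mathbf{MU}}
\DeclareMathOperator{\dlog}{dlog}

\title{Homology of finite groups and projective varieties}
\author{Claude}
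\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Milnor, smooth projective varieties generate the complex
cobordism ring. By a theorem of Serre, every finite group is the fundamental
group of such a variety. We show that these two theorems have no common
generalization. For every $n\geq 2$ and every prime $p$, there is a finite
$p$-group $G$ and a class in $H_{2n}(G,\ZZ)$ which is carried by a stably complex
manifold but is not an integral combination of classes carried by projective
varieties. This gives a purely topological obstruction to the algebraicity of
torsion classes which complex cobordism does not detect. It already occurs in
dimension $5$, at every prime. The main step is a version with finite
coefficients of the Castelnuovo--de Franchis theorem, proved by $p$-adic Hodge
theory with no assumption on the reduction.
\end{abstract}

\subjclass[2020]{14C25, 14F45, 14G22, 20J06, 57R77}
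\keywords{Complex cobordism, fundamental class, finite groups, cup-products,
integral Hodge conjecture}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notations}

The letter $p$ denotes a prime number and $q=p^r$ a power of it, with $r\geq 1$.
We write $C$ for the completed algebraic closure of $\mathbb Q_p$, $\cO_C$ for its
ring of integers and $v$ for its valuation, normalized by $v(p)=1$. We fix a
compatible system $(\zeta_{p^k})$ of primitive roots of unity in $C$, use it to
identify $\mu_q$ with $\ZZ/q$, and put $\lambda=\zeta_p-1$. Thus
$v(\lambda)=1/(p-1)$. The Kummer class of an invertible function $a$ is denoted
by $\kappa(a)\in H^1_{\et}(-,\ZZ/q)$.

Varieties are irreducible. The homology and cohomology of a complex variety are
those of its space of complex points. We write $\MU_*$ for complex bordism.

Let $s=(s_{ij})$ be an alternating $m\times m$ matrix with integer entries. For
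vectors $u,w$ with $m$ coordinates in a commutative ring, and for a family
$\alpha=(\alpha_1,\dots,\alpha_m)$ of cohomology classes of degree one, we put
$$
s(u,w)=\sum_{i<j}s_{ij}(u_iw_j-u_jw_i),\qquad
s(\alpha)=\sum_{i<j}s_{ij}\,\alpha_i\cup\alpha_j .
$$

\section{Introduction}

In algebraic topology, the problem of representing a homology class by a
manifold is governed by bordism. For stably complex manifolds, the representable
classes of a space $T$ are those in the image of $\MU_*(T)\to H_*(T,\ZZ)$.

In algebraic geometry one wants the manifold to be a projective variety. Over a
point this costs nothing: Milnor proved that $\MU_*$ is generated by smooth
projective varieties (see \cite{Sto}). When $T$ is the classifying space of an
infinite group, harmonic theory imposes strong restrictions. They are expressed
with real coefficients, and say nothing about finite groups. Indeed every finite
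group $G$ is the fundamental group of a smooth projective variety \cite{Ser},
and such varieties approximate $BG\times\CC\mathbb P^\infty$ up to any given
dimension \cite{AH}. We show in this article that there are nevertheless
restrictions for finite groups.

\subsection{The question}

Let $G$ be a finite group. Denote by $H^{\mathrm{alg}}_{2n}(G)$ the subgroup of
$H_{2n}(G,\ZZ)$ generated by the classes $f_*[Y]$, where $Y$ is a complex
projective variety of dimension $n$ and $f:Y\to BG$ is a continuous map. By
resolution of singularities it is enough to consider smooth $Y$. Hence
\begin{equation}\label{eq:question}
H^{\mathrm{alg}}_{2n}(G)\subset
\operatorname{Im}\big(\MU_{2n}(BG)\to H_{2n}(G,\ZZ)\big).
\end{equation}
Is this an equality? It would be one if Milnor's theorem extended to manifolds
with a free action of $G$. Equality holds for $n\leq 1$, because every closed
oriented surface underlies a projective curve.

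\subsection{Main statements}

The answer is negative in all the remaining degrees.

\smallskip\noindent(\textbf{th. \ref{thm:main}})
For every $n\geq 2$ and every prime $p$, there is a finite $p$-group $G$ of
nilpotency class two for which the inclusion \eqref{eq:question} is strict. If
$p>6n+1$, one can take $G$ of exponent $p$.

\smallskip
The groups are explicit. The obstruction is a constraint on the cohomology rings
of projective varieties with finite coefficients. Say that a set $S$ of
alternating integer matrices is \emph{$p$-anisotropic} if, in characteristic
$p$, no plane is isotropic for all its members.

\smallskip\noindent(\textbf{th. \ref{thm:cdf}})
Let $Y$ be a smooth complex projective variety of dimension $n$. Let
$\alpha_1,\dots,\alpha_m\in H^1(Y,\ZZ/q)$ satisfy $s(\alpha)=0$ for all $s$ in a
$p$-anisotropic set. If a product of $l\geq n+2$ of these classes has order
$p^e$, then
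$$
e\leq \frac{2r}{3}+\frac{l}{p-1}+(n+1)\,v(l!).
$$
In particular the product is zero when $q=p>3l+1$.

\smallskip
We deduce the following statement about algebraic cycles.

\smallskip\noindent(\textbf{cor. \ref{cor:hodge}})
For every prime $p$ there is a smooth projective fivefold $W$ and a $p$-primary
torsion class in $H^6(W,\ZZ)$ which comes from complex cobordism, but is
algebraic on no smooth projective variety homotopy equivalent to $W$.

\subsection{The method}

With complex coefficients, the analogue of theorem \ref{thm:cdf} is classical.
Let $\omega_i$ be the holomorphic part of $\alpha_i$. The relations force
$\omega_i\wedge\omega_j=0$ at each point, and a product of $n+2$ classes then
vanishes for reasons of type.

A torsion class has no holomorphic part. We move $Y$ to the field $C$ and attach
to the class $\kappa(a)$ the form $\dlog a$, which is well defined modulo $q$.
The relations force these forms to be proportional modulo $q^{1/3}$ at every
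point of the adic space $X$ of $Y$. The argument by type is replaced by the
Leray filtration from the \'etale site of $X$ to its underlying space, which has
cohomological dimension at most $n$. Scholze's primitive comparison theorem
brings the result back to coefficients $\ZZ/q$.

We work at all points of $X$ rather than on a semistable model. Passing to an
alteration would multiply the fundamental class by an uncontrolled power of $p$.

\subsection{Outline of the work}

Section 2 contains the linear algebra, the list of the results that we quote,
and the derivation which links differential forms with Kummer classes. In
section 3 we prove that the classes $\alpha_i$ locally factor through a flat
sheaf of rank at most one. Section 4 deduces the bound on cup-products. In
section 5 we construct the groups, prove the main theorem and give two
illustrations.

\subsection{Final commentary}

The topological reading of the Castelnuovo--de Franchis theorem is due to
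Catanese \cite{Cat}. For restrictions coming from infinite groups, and from
nilpotent groups in particular, see Carlson and Toledo \cite{CT1,CT2}. Central
extensions of abelian groups whose commutator forms have few common isotropic
planes were used by Bogomolov \cite{Bog} to produce unramified Brauer classes.
Our groups are of this kind.

The use of $p$-adic Hodge theory to study mod $p$ cohomology of complex
varieties goes back to Bloch and Esnault \cite{BE}. It was developed for covers
with $p$-group monodromy by Farb, Kisin and Wolfson \cite{FKW}. These works
choose varieties with suitable reduction at $p$. Here we need a statement valid
for all varieties.

The first non-algebraic torsion classes are those of Atiyah and Hirzebruch
\cite{AH}. Totaro \cite{Tot} explained them by the fact that algebraic classes
lift to complex cobordism. Soul\'e and Voisin \cite{SV} observed that the
Atiyah--Hirzebruch obstruction concerns only primes which are small compared
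with the dimension. They obtained examples at large primes by Koll\'ar's
degeneration method, which applies to very general members of a family. Our
obstruction exists at all primes in a fixed dimension, and depends only on the
homotopy type.

We consider only free actions, and make no claim about bordism of actions with
fixed points. We do not expect the constant $2/3$ to be optimal.

\section{The general setting}

\subsection{Anisotropic sets of forms}

\begin{df}
A set $S$ of alternating $m\times m$ integer matrices is
\emph{$p$-anisotropic} if, for every field $k$ of characteristic $p$ and all
linearly independent $u,w\in k^m$, there is $s\in S$ with $s(u,w)\neq 0$.
\end{df}

\begin{ex}\label{ex:forms}
For $3\leq k\leq 2m-1$, define $s_k$ by
$$
s_k(u,w)=\sum_{i<j,\ i+j=k}(u_iw_j-u_jw_i).
$$
These $2m-3$ forms make up a $p$-anisotropic set for every $p$. Indeed, any
plane has a basis $u,w$ whose first non-zero coordinates are in positions $i$
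and $j$, with $i<j$. A minor $u_aw_b-u_bw_a$ with $a<b$ vanishes unless
$a\geq i$ and $b\geq j$. Hence $s_{i+j}(u,w)=u_iw_j\neq 0$.
\end{ex}

\begin{lm}\label{lm:minors}
Let $S$ be $p$-anisotropic and let $V$ be a valuation ring of residue
characteristic $p$. If $u,w\in V^m$ satisfy $s(u,w)\in qV$ for all $s\in S$, then
$u_iw_j-u_jw_i\in qV$ for all $i,j$.
\end{lm}
\begin{proof}
We may assume that $u,w$ span a plane $P$ over the fraction field. Finitely
generated torsion-free $V$-modules are free. So $P\cap V^m$ is a free direct
summand of $V^m$; let $u',w'$ be a basis. Write $u\wedge w=t\,u'\wedge w'$ with
$t\in V$. The reductions of $u',w'$ are independent, so $s(u',w')$ is a unit
for some $s\in S$. Since $s(u,w)=t\,s(u',w')$, we get $t\in qV$.
\end{proof}

\subsection{The results that we use}

\begin{num}\label{facts}
Let $Y$ be a smooth projective variety of dimension $n$ over $C$, and let $X$
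be the associated adic space. For $x\in X$, the ring $\cO_{X,x}$ is local. Its
residue field $K$ carries a valuation ring $K^+$ with $K^+\cap C=\cO_C$, and
$\cO^+_{X,x}$ is the preimage of $K^+$. The valuation is continuous: the powers
of any non-zero $\varpi\in\cO_C$ with $v(\varpi)>0$ are cofinal in the value
group. The maximal ideal of $\cO_{X,x}$ is a $C$-vector space, so that
\begin{equation}\label{eq:stalk}
\cO^+_{X,x}/q=K^+/q .
\end{equation}
We use the following theorems.
\begin{enumerate}
\item[(Dim)] The topological space $X$ is spectral of Krull dimension $n$
\cite[\S1.8]{Hub}. Hence $H^i(X,F)=0$ for $i>n$ and every abelian sheaf $F$ on
this space \cite{Sche}.
\item[(Comp)] One has $H^i(Y_{\et},\ZZ/q)=H^i(X_{\et},\ZZ/q)$ \cite[\S3.7]{Hub}.
The kernel and cokernel of
$$
H^i(X_{\et},\ZZ/q)\otimes_{\ZZ_p}\cO_C\longrightarrow H^i(X_{\et},\cO^+/q)
$$
are killed by the maximal ideal of $\cO_C$. For $q=p$ this is
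\cite[th. 5.1]{Scho}. The general case follows by the five lemma, since $\cO_C$
is flat over $\ZZ_p$.
\item[(Per)] On the pro-\'etale site of $X$ there is a surjection of sheaves of
$W(\cO_C^\flat)$-algebras
$\theta:\Ainf=W(\hat\cO^{\flat+})\to\hat\cO^+$. Its kernel is generated by the
non-zero-divisor
$$
\xi=([\varepsilon]-1)/([\varepsilon^{1/p}]-1),\qquad
\varepsilon=(1,\zeta_p,\zeta_{p^2},\dots).
$$
One has $\hat\cO^+/q=\cO^+/q$, and the pro-\'etale cohomology of this sheaf on a
quasi-compact open subset is its \'etale cohomology \cite[\S\S3, 4, 6]{Scho}.
\item[(Tors)] For every extension of valued fields $C\subset K$, of arbitrary
rank, the module of K\"ahler differentials $\Omega_{K^+/\cO_C}$ is torsion-free
\cite[th. 6.5.20]{GR}. This uses that $C$ is algebraically closed.
\item[(Symb)] For every field $K$ of characteristic zero, the Galois symbol
$K_2(K)/q\to H^2(K,\mu_q^{\otimes 2})$ is an isomorphism \cite{MS}.
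\end{enumerate}
\end{num}

\subsection{A derivation}

The next lemma is the usual construction of the Hodge--Tate map in degree one,
due to Fontaine and Faltings; compare \cite[\S8]{BMS}.

\begin{lm}\label{lm:derivation}
For quasi-compact open subsets $U\subset X$, there are $\cO_C$-linear
derivations
$$
D:\cO^+(U)\to H^1(U_{\et},\cO^+/q),
$$
compatible with restriction, such that $D(a)=\lambda\,a\,\kappa(a)$ whenever
$a\in\cO^+(U)$ is invertible in $\cO(U)$.
\end{lm}
\begin{proof}
By (Per) we have a square-zero extension of pro-\'etale sheaves of rings
$$
0\to\hat\cO^+\xrightarrow{\ \xi\ }\Ainf/\xi^2\xrightarrow{\ \theta\ }\hat\cO^+\to 0.
$$
Let $D$ be its connecting homomorphism, followed by reduction modulo $q$. It is
computed by taking differences of local lifts, so it is a derivation. It
vanishes on $\cO_C$, whose elements lift to $W(\cO_C^\flat)$.

Let $a$ be as in the statement. The compatible systems of $p$-power roots of $a$
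form a pro-\'etale $\ZZ_p(1)$-torsor over $U$, whose class modulo $q$ is
$\kappa(a)$. On this torsor we have a section $a^\flat$ of $\hat\cO^{\flat+}$,
and $\theta([a^\flat])=a$. Two systems of roots differ by $\varepsilon^c$, with
$c$ a continuous $\ZZ_p$-valued function. The two lifts of $a$ then differ by
$([\varepsilon^c]-1)[a^\flat]$.

The map $c\mapsto([\varepsilon^c]-1)/\xi \bmod \xi$ is additive. It sends $1$ to
$\theta([\varepsilon^{1/p}]-1)=\lambda$. Locally $c$ is an integer plus a
multiple of $q$, so this map is $c\mapsto\lambda c$ modulo $q$. This proves the
formula, with the sign of $D$ chosen to agree with that of $\kappa$.
\end{proof}

\section{The rank one property}

\begin{num}\label{setup}
In this section $Y$ and $X$ are as in \ref{facts}. We are given a
$p$-anisotropic set $S$ and classes
$\alpha_1,\dots,\alpha_m\in H^1(Y_{\et},\ZZ/q)$ such that $s(\alpha)=0$ for all
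$s\in S$. We choose $\pi\in\cO_C$ with $\pi^3=q$, and a non-zero
$\varpi\in\cO_C$ with $v(\varpi)>0$.

Let $\nu$ be the projection from $X_{\et}$ to the topological space $X$. We put
$$
\cR=\cO^+/\pi\ \text{ on } X_{\et},\qquad \cA=\nu_*\cR,\qquad \cH=R^1\nu_*\cR .
$$
Let $\beta_i\in H^1(X_{\et},\cR)$ be $\lambda\varpi$ times the image of
$\alpha_i$. These classes define a morphism of $\cA$-modules
$\beta:\cA^m\to\cH$.
\end{num}

\subsection{Logarithmic forms}

\begin{num}\label{forms}
Let $\cW=\Omega_{\cO_X^+/\cO_C}/q$, a sheaf on the topological space $X$. Fix
$x\in X$, with valued residue field $(K,K^+)$, and put
$\Omega=\Omega_{K^+/\cO_C}$. By \eqref{eq:stalk}, $\cW_x=\Omega/q\Omega$. By
(Tors), $\Omega$ is a submodule of $\Omega_{K/C}$.

Call $a\in K^\times$ \emph{normalized} if $a$ and $\varpi/a$ both lie in $K^+$.
By continuity of the valuation, every element of $K^\times$ becomes normalized
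after multiplication by a power of $\varpi$. This does not change $\dlog a$.
For normalized $a$ we have $\varpi\dlog a=(\varpi/a)\,da$. Hence
\begin{equation}\label{eq:dlog}
\varpi\dlog a\in\Omega\qquad\text{for all } a\in K^\times .
\end{equation}

Zariski locally on $Y$, the class $\alpha_i$ is a Kummer class. Constants have
trivial Kummer class. So near any point of $X$ we can write
$\alpha_i=\kappa(a_i)$, where $a_i$ and $\varpi/a_i$ are sections of $\cO_X^+$.
This gives a local section $(\varpi/a_i)\,da_i$ of $\cW$. Two choices of $a_i$
differ locally by a $q$-th power, so by \eqref{eq:dlog} the resulting sections
have the same germs. They glue to a section
$$
\omega_i\in H^0(X,\cW).
$$
The derivations of lemma \ref{lm:derivation} induce an $\cO_X^+$-linear map
$\delta:\cW/\pi\to\cH$. Locally
$\delta(\omega_i)=(\varpi/a_i)D(a_i)=\lambda\varpi\,\kappa(a_i)$. Thus
$\delta(\omega_i)$ is the section of $\cH$ defined by $\beta_i$.
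\end{num}

\begin{lm}\label{lm:proportional}
Fix $x\in X$ and keep the notations above. Let $\eta_i=\varpi\dlog a_i\in\Omega$,
which lifts the germ of $\omega_i$. Assume that some $\eta_i$ is not in
$\pi\Omega$. Then there are an index $j$ and elements $h_1,\dots,h_m\in K^+$,
with $h_j=1$, such that
$$
\eta_j\notin\pi\Omega,\qquad \eta_i-h_i\eta_j\in\pi^2\Omega\quad\text{for all } i.
$$
\end{lm}
\begin{proof}
We may replace $S$ by a finite subset generating the same group of matrices.
Pull back the relation $s(\alpha)=0$ along $\operatorname{Spec}K\to Y$. By
(Symb), the element $\sum_{i<j}s_{ij}\{a_i,a_j\}$ of $K_2(K)$ is $q$ times a
finite sum of symbols $\{f,g\}$. Apply the homomorphism
$\{f,g\}\mapsto\dlog f\wedge\dlog g$ and multiply by $\varpi^2$. We obtain, in
$\Lambda^2_K\Omega_{K/C}$,
\begin{equation}\label{eq:relation}
\sum_{i<j}s_{ij}\,\eta_i\wedge\eta_j
=q\sum(\varpi\dlog f)\wedge(\varpi\dlog g).
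\end{equation}
Let $L$ be the $K^+$-module generated by the $\eta_i$ and by the finitely many
forms $\varpi\dlog f$, $\varpi\dlog g$ occurring here, for all $s\in S$. By
\eqref{eq:dlog} it is contained in $\Omega$. It is therefore free of finite
rank, and $\Lambda^2L$ injects into $\Lambda_K^2\Omega_{K/C}$.

Choose a basis $(e_c)$ of $L$ and write $\eta_i=\sum_c\eta_{ic}e_c$. Taking the
coefficient of $e_c\wedge e_d$ in \eqref{eq:relation} gives
$s(\eta_{\bullet c},\eta_{\bullet d})\in qK^+$ for all $s\in S$. By lemma
\ref{lm:minors}, all the $2\times 2$ minors of the matrix $(\eta_{ic})$ lie in
$qK^+$.

Let $t=\eta_{jd}$ be an entry of this matrix which divides all the others. By
assumption $t\notin\pi K^+$, so $t$ divides $\pi$. Put $h_i=\eta_{id}/t$. The
coordinates of $\eta_i-h_i\eta_j$ are minors divided by $t$. They lie in
$(q/t)K^+\subset\pi^2K^+$. Finally, if $\eta_j$ were in $\pi\Omega$, then all
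the $\eta_i$ would be.
\end{proof}

\subsection{A flat quotient}

\begin{prop}\label{prop:rankone}
The morphism $\beta:\cA^m\to\cH$ factors through an $\cA$-module $\cN$ whose
stalks are free of rank $0$ or $1$.
\end{prop}
\begin{proof}
Put $\cA_0=\cO_X^+/\pi$, a sheaf on the topological space $X$. Let $Z\subset X$
be the union of the supports of the images of the $\omega_i$ in $\cW/\pi$. It is
closed; let $\iota:Z\to X$ be the inclusion. Let $\cK\subset\cA_0^m$ be the
image of the kernel of
$$
(\cO_X^+)^m\to\cW/\pi^2,\qquad (u_i)\mapsto\sum u_i\omega_i .
$$
We put $\cN_0=\iota_*\iota^{-1}(\cA_0^m/\cK)$. This is a quotient of $\cA_0^m$.

The morphism $\cA_0^m\to\cW/\pi$ defined by the $\omega_i$ kills $\cK$, and is
zero on stalks outside $Z$. So it factors through $\cN_0$.

The stalks of $\cN_0$ outside $Z$ are zero. Let $x\in Z$, and take $j$ and the
$h_i$ from lemma \ref{lm:proportional}. We claim that $\cK_x$ is the kernel of
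the surjective linear form
$$
h:(K^+/\pi)^m\to K^+/\pi,\qquad (u_i)\mapsto\sum h_iu_i .
$$
Let $(b_i)$ be the standard basis. The kernel of $h$ is generated by the vectors
$b_i-h_ib_j$, and these lie in $\cK_x$. Conversely, suppose that
$\sum u_i\eta_i\in\pi^2\Omega$ with $u_i\in K^+$, and put $c=\sum h_iu_i$. Then
$c\,\eta_j\in\pi^2\Omega$. If $c\notin\pi K^+$, then $c$ divides $\pi$. As
$\Omega$ is torsion-free, this gives $\eta_j\in\pi\Omega$, a contradiction. The
claim follows. Thus $\cN_{0,x}$ is free of rank one over $\cA_{0,x}$.

Composing with $\delta$, we see that the morphism $\cA_0^m\to\cH$ defined by the
$\beta_i$ factors through $\cN_0$. We take $\cN=\cN_0\otimes_{\cA_0}\cA$.
\end{proof}

\section{Cup-products}

\subsection{The symmetrization argument}

\begin{prop}\label{prop:symmetrization}
In the situation of \ref{setup}, let $l\geq n+2$. Then, for any indices
$i_1,\dots,i_l$,
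$$
(l!)^{n+1}\,\beta_{i_1}\cup\dots\cup\beta_{i_l}=0\quad\text{in } H^l(X_{\et},\cR).
$$
\end{prop}
\begin{proof}
We work in the derived category of $\cA$-modules on the topological space $X$.
All tensor products are derived.

Put $T=\tau_{\leq 1}R\nu_*\cR$, so that $H^1(X,T)=H^1(X_{\et},\cR)$. There is a
distinguished triangle $\cA\to T\to\cH[-1]\to\cA[1]$. Let
$\cA^m\to\cN\to\cH$ be the factorization of proposition \ref{prop:rankone}.
Complete the composite $\cN[-1]\to\cH[-1]\to\cA[1]$ to a distinguished triangle
$$
\cA\to B\to\cN[-1]\to\cA[1],
$$
and choose $B\to T$ giving a morphism of triangles. We obtain a commutative
diagram with exact rows:
$$
\begin{array}{ccccccc}
H^1(X,\cA)&\to&H^1(X,B)&\to&H^0(X,\cN)&\to&H^2(X,\cA)\\
\|&&\downarrow&&\downarrow&&\|\\
H^1(X,\cA)&\to&H^1(X,T)&\to&H^0(X,\cH)&\to&H^2(X,\cA).
\end{array}
$$
The image of $\beta_i$ in $H^0(X,\cH)$ comes from $H^0(X,\cN)$. By a diagram
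chase, $\beta_i$ lifts to a class $\tilde\beta_i\in H^1(X,B)$.

The cup-product makes $R\nu_*\cR$ a commutative monoid. So it gives a morphism
$$
\mu:B^{\otimes l}\to R\nu_*\cR
$$
which is invariant under the symmetric group $\mathfrak S_l$. It sends
$\gamma=\tilde\beta_{i_1}\otimes\dots\otimes\tilde\beta_{i_l}\in
H^l(X,B^{\otimes l})$ to $\beta_{i_1}\cup\dots\cup\beta_{i_l}$. Let
$N=\sum_{\sigma\in\mathfrak S_l}\sigma$, an endomorphism of $B^{\otimes l}$. Then
$\mu\circ N=l!\,\mu$.

We claim that $N$ is zero on the cohomology sheaves
$\mathcal H^j(B^{\otimes l})$ for $j\geq 2$. This can be checked on stalks. As
$\cN_x$ is free, $B_x$ is isomorphic to $\cA_x$ or to $\cA_x\oplus\cA_x[-1]$. In
the first case there is nothing to prove. In the second,
$H^j(B_x^{\otimes l})$ is free, with a basis $(e_I)$ indexed by the subsets
$I\subset\{1,\dots,l\}$ with $j$ elements. A transposition $\tau$ of two
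elements of $I$ sends $e_I$ to $-e_I$, by the sign rule. Since $N$ is a sum of
terms $\sigma(1+\tau)$, it kills $e_I$. This proves the claim.

Consider the spectral sequence
$$
E_2^{i,j}=H^i\big(X,\mathcal H^j(B^{\otimes l})\big)\Longrightarrow
H^{i+j}(X,B^{\otimes l}).
$$
By (Dim), only the terms with $0\leq i\leq n$ contribute. In total degree $l$
they have $j\geq l-n\geq 2$, so $N$ acts on them by zero. Hence $N^{n+1}=0$ on
$H^l(X,B^{\otimes l})$, and $(l!)^{n+1}\mu(\gamma)=\mu(N^{n+1}\gamma)=0$.
\end{proof}

\subsection{The Castelnuovo--de Franchis theorem with finite coefficients}

\begin{thm}\label{thm:cdf}
Let $Y$ be a smooth complex projective variety of dimension $n$, let $q=p^r$,
and let $S$ be a $p$-anisotropic set of $m\times m$ matrices. Let
$\alpha_1,\dots,\alpha_m\in H^1(Y,\ZZ/q)$ satisfy $s(\alpha)=0$ for all $s\in S$.
Let $l\geq n+2$, and let $p^e$ be the order of a product
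$u=\alpha_{i_1}\cup\dots\cup\alpha_{i_l}$ in $H^l(Y,\ZZ/q)$. Then
$$
e\leq\frac{2r}{3}+\frac{l}{p-1}+(n+1)\,v(l!).
$$
In particular, $u=0$ if $q=p>3l+1$.
\end{thm}
\begin{proof}
Choose an isomorphism of fields $\CC\simeq C$. Singular and \'etale cohomology
with finite coefficients agree, so we are in the situation of \ref{setup}, with
an arbitrary $\varpi$. By proposition \ref{prop:symmetrization}, the class
$$
(l!)^{n+1}(\lambda\varpi)^l\,u\in H^l(X_{\et},\cO^+/q)
$$
vanishes modulo $\pi$. The exact sequence
$$
0\to\cO^+/\pi^2\xrightarrow{\ \pi\ }\cO^+/q\to\cO^+/\pi\to 0
$$
shows that it is killed by $\pi^2$. By (Comp), the element $u\otimes 1$ of
$H^l(Y_{\et},\ZZ/q)\otimes_{\ZZ_p}\cO_C$ is therefore killed by
$\pi^2(l!)^{n+1}\lambda^l\varpi^{l+1}$. By flatness its annihilator is
$p^e\cO_C$. Hence
$$
e\leq\frac{2r}{3}+(n+1)\,v(l!)+\frac{l}{p-1}+(l+1)\,v(\varpi),
$$
and we let $v(\varpi)$ tend to $0$. If $r=1$ and $p>3l+1$, the bound is less
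than $1$.
\end{proof}

\begin{rem}
The relations $s(\alpha)=0$ were used only after restriction to fields, in lemma
\ref{lm:proportional}. So it is enough to assume that each $s(\alpha)$ is the
reduction modulo $q$ of the class of a divisor.
\end{rem}

\section{Finite groups}

\subsection{A nilpotent group}

\begin{num}\label{groups}
Fix $n\geq 2$ and choose $m\geq 2n$ such that
\begin{equation}\label{eq:count}
\binom{m}{2n}>(2m-3)\binom{m}{2n-2}.
\end{equation}
This holds for large $m$. For $n=2$ one can take $m=28$.

For a commutative ring $R$, let $\Gamma(R)$ be the set $R^m\times R^{2m-3}$, the
coordinates of the second factor being indexed by $3\leq k\leq 2m-1$. We give it
the group law
$$
(a,z)(a',z')=\big(a+a',\,z+z'+b(a,a')\big),\qquad
b_k(a,a')=\sum_{i<j,\ i+j=k}a_ia'_j .
$$
It is a central extension of $R^m$ by $R^{2m-3}$. The coordinates $a_i$ are
homomorphisms and define classes $\alpha_i\in H^1(\Gamma(R),R)$. For the forms
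$s_k$ of example \ref{ex:forms}, the class $s_k(\alpha)$ is represented by the
cocycle $b_k$. This is the coboundary of the function $-z_k$. Hence
\begin{equation}\label{eq:grouprel}
s_k(\alpha)=0\quad\text{in } H^2(\Gamma(R),R),\qquad 3\leq k\leq 2m-1 .
\end{equation}
\end{num}

\begin{prop}\label{prop:manifold}
Let $p$ be a prime. There are a closed stably complex manifold $M$ of dimension
$2n$, a map $f:M\to B\Gamma(\ZZ)$ and indices $i_1<\dots<i_{2n}$ such that the
integer
$$
d=\langle\alpha_{i_1}\cup\dots\cup\alpha_{i_{2n}},f_*[M]\rangle
$$
is non-zero. If $p>2n$, one can take $d$ prime to $p$.
\end{prop}
\begin{proof}
The homology spectral sequence of the central extension is
$$
E^2_{a,b}=\Lambda^a(\ZZ^m)\otimes\Lambda^b(\ZZ^{2m-3})\Longrightarrow
H_{a+b}(\Gamma(\ZZ),\ZZ).
$$
By \eqref{eq:count}, the differential $E^2_{2n,0}\to E^2_{2n-2,1}$ has a non-zero
kernel. Its target is free, so the kernel contains a primitive element $w$ of
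$\Lambda^{2n}(\ZZ^m)$. Choose $i_1<\dots<i_{2n}$ such that the corresponding
coordinate of $w$ is prime to $p$.

For $t\in\ZZ$, the map $(a,z)\mapsto(ta,t^2z)$ is an endomorphism of the
extension. It acts on $E^2_{a,b}$ by $t^{a+2b}$. So for $3\leq j\leq 2n$ the
image of the differential $E^j_{2n,0}\to E^j_{2n-j,j-1}$ is killed by
$t^{2n}(t^{j-2}-1)$. Taking $t=2$, we see that a non-zero multiple of $w$ is the
image of a class $c\in H_{2n}(\Gamma(\ZZ),\ZZ)$. If $p>2n$, take for $t$ a
primitive root modulo $p$; the multiple is then prime to $p$.

Finally, $\MU_{2n}(-)\to H_{2n}(-,\ZZ)$ is surjective rationally. It is surjective
after localization at $p$ when $2n\leq 2p-2$, because $\mathbf{BP}$ is a summand
of $\MU_{(p)}$ and has no homotopy in degrees strictly between $0$ and $2p-2$
\cite[chap. 4]{Rav}. So a non-zero multiple of $c$, prime to $p$ if $p>2n$, is of
the form $f_*[M]$.
\end{proof}

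\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $n\geq 2$, let $p$ be a prime, and put $G=\Gamma(\ZZ/p^r)$. If $r$ is large
enough, there is a closed stably complex manifold $M$ of dimension $2n$, with a
map to $BG$, whose class in $H_{2n}(G,\ZZ)$ does not lie in
$H^{\mathrm{alg}}_{2n}(G)$.

If $p>6n+1$, this holds for $r=1$, and $G$ then has exponent $p$. In particular,
for $n=2$ and $p\geq 17$ one can take $G$ of order $p^{81}$.
\end{thm}
\begin{proof}
Take $M$, $i_1,\dots,i_{2n}$ and $d$ from proposition \ref{prop:manifold}. They do
not depend on $r$. We map $M$ to $BG$ by reduction modulo $q=p^r$. Evaluation of
$\alpha_{i_1}\cup\dots\cup\alpha_{i_{2n}}$ is a homomorphism
$$
\varphi:H_{2n}(G,\ZZ)\to\ZZ/q,
$$
which sends the class of $M$ to $d$.

Let $Y$ be a smooth projective variety of dimension $n$, with a map to $BG$. By
\eqref{eq:grouprel} and example \ref{ex:forms}, the pullbacks of the $\alpha_i$
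satisfy the hypothesis of theorem \ref{thm:cdf}. We apply it with
$l=2n\geq n+2$. The class of $Y$ is sent by $\varphi$ to an element of order at
most $p^E$, where
$$
E=\frac{2r}{3}+\frac{2n}{p-1}+(n+1)\,v\big((2n)!\big).
$$
Such elements form a subgroup of $\ZZ/q$, which therefore contains
$\varphi(H^{\mathrm{alg}}_{2n}(G))$. It does not contain $d$ when $r-v(d)>E$, that
is, when
$$
\frac r3>v(d)+\frac{2n}{p-1}+(n+1)\,v\big((2n)!\big).
$$
This holds for large $r$. If $p>6n+1$, the right hand side is $2n/(p-1)<1/3$, so
it holds for $r=1$. For $p$ odd and $r=1$ we have
$(a,z)^p=\big(pa,\,pz+\binom p2 b(a,a)\big)=1$. The order of $G$ is
$q^{3m-3}$, which is $p^{81}$ for $m=28$ and $q=p$.
\end{proof}

\begin{rem}
The proof shows that $p^j$ times the class of $M$ is still outside
$H^{\mathrm{alg}}_{2n}(G)$ when $r$ is large compared with $j$. So for fixed
$n\geq 2$, no non-zero integer kills the cokernel of \eqref{eq:question} for all
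finite $p$-groups.
\end{rem}

\subsection{Two illustrations}

\begin{num}\textit{Non-algebraic torsion classes}.---
A torsion class of even degree on a smooth projective variety is an integral
Hodge class. Theorem \ref{thm:main} gives counterexamples to the integral Hodge
conjecture which persist under any change of the algebraic structure.
\end{num}

\begin{cor}\label{cor:hodge}
Let $n\geq 2$, let $N\geq 2n+1$ and let $p$ be a prime. There are a smooth
complex projective variety $W$ of dimension $N$ and a $p$-primary torsion class
$c\in H_{2n}(W,\ZZ)=H^{2N-2n}(W,\ZZ)$ such that:
\begin{enumerate}
\item $c$ lies in the image of $\MU_{2n}(W)$;
\item for every projective variety $W'$ and every continuous map $g:W'\to W$,
the class $c$ is not the image under $g_*$ of the class of an algebraic cycle.
\end{enumerate}
\end{cor}
\begin{proof}
Let $G$ and $M$ be as in theorem \ref{thm:main}. The Godeaux--Serre construction
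and the Lefschetz theorem give a smooth projective variety $W$ of dimension $N$
with an $N$-connected map $W\to BG\times\CC\mathbb P^\infty$
(\cite{Ser}, \cite[\S6]{AH}). As $2n<N$, this map induces isomorphisms on
$H_{2n}$ and on $\MU_{2n}$.

Let $c$ correspond to the class of $M\to BG\times\{\ast\}$. It is $p$-primary
torsion since $G$ is a $p$-group, and it satisfies (1). An algebraic $n$-cycle on
$W'$ is sent by $W'\to W\to BG$ into $H^{\mathrm{alg}}_{2n}(G)$, whereas $c$ is
not. This gives (2).
\end{proof}

\begin{num}\textit{Four-manifolds with finite fundamental group}.---
In real dimension $4$ the obstruction can be read from the cohomology ring
modulo $p$.
\end{num}

\begin{cor}
Let $p\geq 17$. There is a closed connected oriented $4$-manifold $M$, whose
fundamental group is a finite $p$-group, with the following property. For every
smooth complex projective surface $Y$, every homomorphism of graded rings
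$H^*(M,\FF_p)\to H^*(Y,\FF_p)$ is zero in degree $4$. In particular, every
continuous map $Y\to M$ has degree divisible by $p$.
\end{cor}
\begin{proof}
Take $G=\Gamma(\FF_p)$ and $M\to BG$ as in the proof of theorem \ref{thm:main},
with $n=2$. By oriented surgeries over $BG$ on $0$-spheres and on circles, we can
make $M$ connected with fundamental group $G$. This does not change its class in
$H_4(G,\ZZ)$. The classes $\alpha_i\in H^1(M,\FF_p)$ satisfy
\eqref{eq:grouprel}, and a product of four of them generates $H^4(M,\FF_p)$.
Their images in $H^1(Y,\FF_p)$ satisfy the same relations. Since $p>13$, theorem
\ref{thm:cdf} shows that the image of this product is zero.
\end{proof}

\end{document}
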